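\documentclass{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\kdim}{\ensuremath{\mathcal{K}\text{-dim }}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cH}{\check H}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Pluripolarity of Topological Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}
\label{sec:introduction}

A subset of $\bbC^n$ is \emph{pluripolar} if some plurisubharmonic
function $u\not\equiv-\infty$ takes the value $-\infty$ at all of its
points. It is often hard to decide whether a given set is pluripolar,
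even if the set is a manifold. A submanifold is \emph{generic} at a
point if its tangent space there spans $\bbC^n$ over $\bbC$.
S.~Pinchuk \cite{Pinchuk} showed that generic manifolds of class $C^3$
are not pluripolar, and A.~Sadullaev \cite{Sadullaev} extended this to
their subsets of positive measure. The required smoothness was later
lowered to $C^1$ (see \cite{Coupet} and \cite{EW}). These proofs attach
analytic disks to the manifold, and for that they need derivatives.

For nowhere generic manifolds the answer does depend on smoothness.
They are pluripolar when real-analytic (E.~Bedford \cite{Bedford}), but
K.~Diederich and J.~E.~Forn{\ae}ss \cite{DF} constructed a smooth curve
which is not pluripolar. Sufficient conditions in terms of Gevrey
classes were given by D.~Coman, N.~Levenberg and E.~A.~Poletsky
\cite{CLP} for curves, and by O.~Eroshkin \cite{Eroshkin} for totally
real manifolds.

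We show that Pinchuk's theorem is a topological fact, which needs no
smoothness at all.

\begin{theorem}
  \label{thm:ball}
  Let $B$ be the closed unit ball of $\bbR^n\subset\bbC^n$, and let
  $f:B\to\bbC^n$ be a continuous map such that
  \[
  |f(x)-x|<\frac{1}{\sqrt2}\qquad\text{for $|x|=1$.}
  \]
  Then $f(B)$ is not pluripolar.
\end{theorem}

Only continuity is assumed inside the ball, and the constant is the
best possible for $n\ge2$. It follows that the image of a continuous
map is not pluripolar as soon as the map has a generic differential at
a single point. It also follows that a generic manifold stays
non-pluripolar under all small continuous perturbations (Corollary
\ref{cor:stable}).

The other landmark in the continuous category is the theorem of
N.~Shcherbina \cite{Shcherbina}: a continuous function with a
pluripolar graph is holomorphic. We remove the assumption that the
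manifold is a graph. By a \emph{topological manifold} in $\bbC^n$ we
mean a subset which is a manifold without boundary in the induced
topology. It may be wildly embedded. A \emph{complex curve} is an
analytic set of pure dimension one in an open subset of $\bbC^n$.

\begin{theorem}
  \label{thm:codim2}
  A topological surface in $\bbC^2$ is pluripolar if and only if it is
  a complex curve. For every $n\ge2$, the complement of a pluripolar
  topological manifold $M\subset\bbC^n$ of dimension $2n-2$ is locally
  pseudoconvex at each point of $M$.
\end{theorem}

Both theorems come from one general principle: the cohomology of a
pluripolar set obeys the restrictions known for a complex hypersurface.
Below $\cH^j$ denotes \v{C}ech cohomology with coefficients in an
arbitrary abelian group.

\begin{theorem}
  \label{thm:stein}
  Let $S$ be a Stein manifold of dimension $n$, and let $Y\subset X$ be
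  compact $\mathcal O(S)$-convex subsets of $S$. If $X\setminus Y$ is
  pluripolar, then
  \[
  \cH^j(X,Y)=0\qquad\text{for $j\ge n$.}
  \]
  Moreover, every singular $n$-cycle with pluripolar support is
  homologous to zero in $S$.
\end{theorem}

Without pluripolarity the vanishing is classical for $j>n$
(\cite{AN}, \cite{Browder}) and false for $j=n$. The gain of one degree
is what the applications need.

A further degree is gained each time the set becomes smaller by one
complex dimension. The appropriate measure of size is the
\emph{Kolmogorov dimension} $\kdim X$ of a compact set, introduced in
\cite{Eroshkin} through the $\ve$-entropy of bounded holomorphic
functions on $X$. It is shown there that $0\le\kdim X\le n$, that $X$
and its polynomially convex hull $\widehat X$ have the same Kolmogorov
dimension, and that $X$ is pluripolar if $\kdim X<n$. In our main
result this analytic invariant replaces the dimension of the ambient
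space in Browder's theorem.

\begin{theorem}
  \label{thm:main}
  Let $Y\subset X$ be polynomially convex compact subsets of $\bbC^n$.
  Then
  \[
  \cH^j(X,Y)=0\qquad\text{for $j>\kdim X$.}
  \]
\end{theorem}

The set $Y$ may be empty. For example, let $X$ be a compact subset of
an $m$-dimensional totally real manifold of Gevrey class $G^s$. Then
$\kdim X\le ms$ by \cite[Theorem 1.3]{Eroshkin}, so $\widehat X$ has no
cohomology in degrees above $ms$, however large $n$ is. We also obtain
a gap theorem for surfaces of arbitrary codimension.

\begin{theorem}
  \label{thm:surface}
  Let $M\subset\bbC^n$ be a topological surface. If $\kdim X<2$ for
  every compact $X\subset M$, then $M$ is a complex curve.
\end{theorem}

\begin{remark}
  The ranges of $j$ in Theorems \ref{thm:stein} and \ref{thm:main}
  cannot be enlarged. The sphere $S^{n-1}\subset\bbR^n$ is polynomially
  convex, lies on a complex quadric, and has Kolmogorov dimension
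  $n-1$. The plane $\bbR^2\subset\bbC^2$ shows that the bound in Theorem
  \ref{thm:surface} is sharp. For $n\ge3$ we do not know whether the
  manifold in Theorem \ref{thm:codim2} must be a complex hypersurface.
  If it is a graph over a domain in $\bbC^{n-1}$, this follows from
  Hartogs' theorem, and we recover the result of \cite{Shcherbina}.
\end{remark}

The idea of confronting pluripolarity with the size of a polynomial
hull comes from Shcherbina's work. The induction by slices is modeled
on the usual proof of Artin's vanishing theorem for affine varieties.

Section \ref{sec:cohomology} collects the facts about cohomology that we
use. In Section \ref{sec:entropy} we define a class of small sets by
means of $\ve$-entropy, and show that it behaves well under hulls,
products and slices. The vanishing theorems are proved in Section
\ref{sec:pairs} and applied to manifolds in Section
\ref{sec:manifolds}.

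\section{Cohomology with Compact Supports}
\label{sec:cohomology}

Fix an abelian group $G$. For a locally compact metrizable space $W$ we
write $H^j_c(W)$ for sheaf cohomology with compact supports and
coefficients in $G$. If $Y\subset X$ are compact, then
$\cH^j(X,Y)=H^j_c(X\setminus Y)$. The following facts, and the sheaf
theory used in Lemma \ref{lem:leray}, can be found in \cite{Bredon}.
\begin{enumerate}
\item[(C1)] If $F$ is closed in $W$, there is an exact sequence
  \[
  H^j_c(W\setminus F)\to H^j_c(W)\to H^j_c(F)\to
  H^{j+1}_c(W\setminus F)\;.
  \]
\item[(C2)] If $W$ is an increasing union of open subsets $W^{(i)}$,
  then $H^j_c(W)=\varinjlim H^j_c(W^{(i)})$.
\item[(C3)] If $G=\bbZ$ and $W$ is a nonempty topological $m$-manifold,
  then $H^m_c(W)\ne0$.
\item[(C4)] If $F$ is a proper, relatively closed subset of a domain in
  $\bbR^m$, then $H^j_c(F)=0$ for $j\ge m$.
\end{enumerate}

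The next result is due to Browder \cite{Browder} for complex
coefficients. For arbitrary coefficients see \cite{AN}, \cite{F94} and
\cite[Section 2.3]{Stout}.

\begin{lemma}
  \label{lem:browder}
  If $X\subset\bbC^n$, $n\ge1$, is compact and polynomially convex,
  then $\cH^j(X)=0$ for $j\ge n$.
\end{lemma}

We write points of $\bbC^n$ as $z=(z_1,z')$. The \emph{slices} of a set
$W\subset\bbC^n$ are
\[
W_t=\{z'\in\bbC^{n-1}:(t,z')\in W\}\;,\qquad t\in\bbC\;.
\]
Here $\bbC^0$ is a point. A subset of $\bbC$ has \emph{zero length} if
its one-dimensional Hausdorff measure vanishes. Such a set is totally
disconnected.

\begin{lemma}
  \label{lem:leray}
  Let $W\subset\bbC^n$ be locally closed, let $T\subset\bbC$ have zero
  length, and let $m$ be an integer. Suppose that $H^b_c(W_t)=0$ for
  $b>m+2$ and all $t$, and also for $b>m$ and $t\notin T$. Then
  $H^j_c(W)=0$ for $j>m+2$.
\end{lemma}
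\begin{proof}
  The Leray spectral sequence with compact supports of $z_1:W\to\bbC$
  converges to $H^{a+b}_c(W)$. Its second page is
  $E_2^{ab}=H^a_c(\bbC,\mathcal S^b)$, where $\mathcal S^b$ is a sheaf
  with stalks $H^b_c(W_t)$. These groups vanish if $a>2$ or $b>m+2$. So
  it is enough to show that $H^a_c(\bbC,\mathcal S)=0$ for $a>0$
  whenever the stalks of a sheaf $\mathcal S$ vanish outside $T$.

  The sheaf $\mathcal S$ is the direct limit of its subsheaves generated
  by finitely many local sections, and $H^a_c$ commutes with direct
  limits. Each of these subsheaves has a finite filtration whose
  quotients are generated by one local section. Hence we may assume that
  $\mathcal S$ is generated by one section over an open set. The support
  $A$ of this section is locally closed and contained in $T$, and the
  stalks of $\mathcal S$ vanish outside $A$. Therefore
  $H^a_c(\bbC,\mathcal S)=H^a_c(A,\mathcal S|_A)$. This is zero for
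  $a>0$, because $A$ is locally compact and totally disconnected.
\end{proof}

\section{Small Sets and $\varepsilon$-entropy}
\label{sec:entropy}

We follow the notation of \cite{KT} and \cite{Eroshkin}. An
\emph{$\ve$-covering} of a totally bounded metric space is a covering by
sets of diameter at most $2\ve$. Let $N_\ve$ be the least cardinality of
such a covering. Let $M_\ve$ be the largest cardinality of an
\emph{$\ve$-distinguishable} subset, that is, of a subset with mutual
distances greater than $\ve$. Then
\begin{equation}
  \label{eq:MN}
  M_{2\ve}\le N_\ve\le M_\ve\;.
\end{equation}

Let $X$ be a compact subset of a bounded domain $D\subset\bbC^n$. Denote
by $A_X^D\subset C(X)$ the set of restrictions to $X$ of holomorphic
functions on $D$ with $|f|\le1$. We write its $\ve$-entropy in the
logarithmic scale:
\[
h_X^D(L)=\log N_{e^{-L}}(A_X^D)\;.
\]
This function increases with $L$ and with $X$, and
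$h^D_{X\cup X'}\le h^D_X+h^D_{X'}$. The Kolmogorov dimension is
\[
\kdim X=\limsup_{L\to\infty}\frac{\log h^D_X(L)}{\log L}-1\;.
\]
Let $q\ge-1$ be an integer. We say that $X$ is \emph{$q$-small} if
\begin{equation}
  \label{eq:small}
  \liminf_{L\to\infty}\frac{h_X^D(L)}{L^{q+2}}=0\;.
\end{equation}
A locally closed set is $q$-small if all its compact subsets are. If
$\kdim X<q+1$, then $X$ is $q$-small. Constant functions give
$h_X^D(L)\ge2L$ for nonempty $X$, so only the empty set is $(-1)$-small.

Let $\Delta(a,r)$ be the open polydisk with center $a$ and radius $r$.
Suppose that $f$ is holomorphic and $|f|\le1$ on $\Delta(a,er)$. By
Cauchy's estimates its homogeneous term of degree $k$ is bounded by
$e^{-k}$ on $\Delta(a,r)$. So its Taylor polynomial $T_Nf$ of degree $N$
at $a$ satisfies
\begin{equation}
  \label{eq:taylor}
  |f-T_Nf|\le e^{-N}\qquad\text{on $\overline{\Delta(a,r)}$.}
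\end{equation}

The first lemma shows that \eqref{eq:small} does not depend on $D$, and
that holomorphic images of $q$-small compact sets are $q$-small. The
argument is the one used in \cite{Eroshkin} for the Kolmogorov
dimension.

\begin{lemma}
  \label{lem:invariance}
  Let $\phi$ be a holomorphic map from a neighborhood of a compact set
  $X\subset\bbC^n$ to $\bbC^k$. Let $D\supset X$ and $D'\supset\phi(X)$
  be bounded domains. There is a constant $C$ such that
  \[
  h^{D'}_{\phi(X)}(L)\le C\,h_X^D(CL)\qquad\text{for $L\ge1$.}
  \]
\end{lemma}
\begin{proof}
  Cover $X$ by polydisks $\Delta(a_i,r_i)$, $i=1,\dots,l$, such that
  $\phi$ maps each $\Delta(a_i,er_i)$ into $D'$. Let $f$ be holomorphic
  on $D'$ with $|f|\le1$, and let $P_if$ be the Taylor polynomial of
  $f\circ\phi$ of degree $N\ge1$ at $a_i$. By Cauchy's estimates
  $|P_if|\le e^{\lambda N}$ on $D$, where $\lambda$ does not depend on
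  $f$ or $N$. Thus $e^{-\lambda N}P_if\in A_X^D$.

  Fix an $e^{-(\lambda+1)N}$-covering of $A_X^D$. Suppose that for every
  $i$ the functions $e^{-\lambda N}P_if$ and $e^{-\lambda N}P_ig$ belong
  to the same set of this covering. Then $|f-g|\le4e^{-N}$ on $\phi(X)$
  by \eqref{eq:taylor}. Hence
  $h^{D'}_{\phi(X)}(N-\log2)\le l\,h_X^D((\lambda+1)N)$.
\end{proof}

The next lemma is in line with the known solutions of Kolmogorov's
problem, which express the leading term of the entropy by the relative
capacity (see \cite{BN}, \cite{Finski}). We include a direct proof.

\begin{lemma}
  \label{lem:pluripolar}
  If $X\subset\bbC^n$ is compact and pluripolar, then
  $h_X^D(L)=o(L^{n+1})$. In particular, $X$ is $(n-1)$-small.
\end{lemma}
\begin{proof}
  By Lemma \ref{lem:invariance} we may assume that
  $X\subset\Delta=\Delta(0,1)$ and $D=\Delta(0,e)$. Fix $A>n+1$. Since
  $X$ is pluripolar, there is a polynomial $P$ of some degree $d\ge1$
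  with $\sup_\Delta|P|=1$ and $\sup_X|P|\le e^{-Ad}$ (see \cite{AT}).

  Let $\mathcal P_N$ be the space of polynomials of degree at most $N$,
  with the norm $\|\cdot\|_2$ of $L^2$ on the unit torus. The Mahler
  measure $\mu(Q)$ is the geometric mean of $|Q|$ over this torus. It is
  multiplicative, $\mu(Q)\le\|Q\|_2$, and
  $\sup_\Delta|Q|\le2^{n\deg Q}\mu(Q)$ by \cite{Mahler}. For large $N$
  put
  \[
  r=\left\lceil\frac{(n+1)N}{Ad}\right\rceil\;,\qquad
  V=P^r\,\mathcal P_{N-rd}\subset\mathcal P_N\;.
  \]
  If $g=P^rQ\in V$ and $\|g\|_2\le1$, then
  $\mu(Q)\le\mu(P)^{-r}\le2^{nrd}$, and so $\sup_\Delta|Q|\le2^{nN}$.
  Therefore
  \begin{equation}
    \label{eq:V}
    \sup_X|g|\le e^{-Ard}2^{nN}\le e^{-N}\;.
  \end{equation}
  The codimension $\kappa$ of $V$ is at most $rd\binom{N+n-1}{n-1}$. So
  $\kappa\le C_nN^n/A$ for large $N$, where $C_n$ depends only on $n$.

  The unit ball of $V^\perp$ has an $e^{-2N}$-net with at most
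  $(3e^{2N})^{2\kappa}$ elements. For large $N$ we have
  $\sup_\Delta|g|\le e^N\|g\|_2$ on $\mathcal P_N$. If $|f|\le1$ on $D$,
  then $\|T_Nf\|_2\le1$. Split $T_Nf$ into its components in $V$ and
  $V^\perp$. By \eqref{eq:taylor} and \eqref{eq:V}, $f$ differs on $X$
  from an element of the net by at most $3e^{-N}$. Hence
  \[
  h_X^D(N-\log3)\le2\kappa(2N+\log3)\;,
  \]
  and $\limsup h_X^D(L)/L^{n+1}\le4C_n/A$. Now let $A\to\infty$.
\end{proof}

We turn to the three operations that appear in the proof of the main
theorem. In the first of them the set $Y$ need not be small.

\begin{lemma}
  \label{lem:hull}
  Let $Y\subset\bbC^n$ be a polynomially convex compact set, possibly
  empty, and let $E$ be a $q$-small compact set. Then
  $\widehat{Y\cup E}\setminus Y$ is $q$-small.
\end{lemma}
\begin{proof}
  Let $K\subset\widehat{Y\cup E}\setminus Y$ be compact. There are
  polynomials $p_1,\dots,p_l$ and a number $\theta>0$ such that
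  $\re p_i\le0$ on $Y$, $\re p_i\le1$ on $E$, and
  $\max_i\re p_i\ge\theta$ on $K$. Let $D$ be a ball containing
  $Y\cup E$. Suppose that $f$ and $g$ are holomorphic and bounded by $1$
  on $D$, and that $|f-g|\le2e^{-L}$ on $E$. The functions
  $(f-g)e^{Lp_i}$ are bounded by $2$ on $Y\cup E$, and therefore on its
  hull. So $|f-g|\le2e^{-\theta L}$ on $K$, which gives
  $h_K^D(\theta L)\le h_E^D(L)$.
\end{proof}

\begin{lemma}
  \label{lem:cylinder}
  Let $Q\subset\bbC$ and $Z\subset\bbC^{n-1}$ be compact. If $Z$ is
  $q$-small, then $Q\times Z$ is $(q+1)$-small.
\end{lemma}
\begin{proof}
  We may assume that $Q$ lies in the unit disk. Let $D'\supset Z$ be a
  bounded domain and $D=\{|z_1|<2\}\times D'$. A holomorphic function
  bounded by $1$ on $D$ has the form $f=\sum_kf_k(z')(z_1/2)^k$, with
  $|f_k|\le1$ on $D'$. If $g$ is another such function and
  $|f_k-g_k|\le2e^{-L}$ on $Z$ for $0\le k<2L$, then $|f-g|\le8e^{-L}$
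  on $Q\times Z$. Hence
  $h^D_{Q\times Z}(L-\log4)\le(2L+1)\,h_Z^{D'}(L)$.
\end{proof}

\begin{lemma}
  \label{lem:slice}
  Let $q\ge0$, and let $W\subset\bbC^n$ be locally closed and $q$-small.
  Then every slice $W_t$ is $q$-small. There is a set $T\subset\bbC$ of
  zero length such that $W_t$ is $(q-1)$-small for $t\notin T$.
\end{lemma}
\begin{proof}
  The first statement follows from Lemma \ref{lem:invariance}. For the
  second, exhaust $W$ by a sequence of compact sets, one of which
  contains any given compact subset. This reduces the problem to a
  compact set $X$, and we may assume that $X\subset D=\Delta(0,1/2)$.
  Let $D'$ be the corresponding polydisk in $\bbC^{n-1}$. For each
  $k\ge3$ choose $L=L_k\ge k$ such that
  \begin{equation}
    \label{eq:Lk}
    h_X^D(3L)<k^{-2}L^{q+2}\;,
  \end{equation}
  and put
  \[
  T_k=\left\{t\in\bbC: h^{D'}_{X_t}(L)\ge k^{-1}L^{q+1}\right\}\;.
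  \]
  This set lies in the disk $|t|<1/2$. Starting with $p_0=1$, choose
  points $t_1,t_2,\ldots\in T_k$, for as long as possible, so that
  \[
  |p_{i-1}(t_i)|\ge e^{-L}\;,\qquad\text{where}\quad
  p_i(t)=(t-t_1)\cdots(t-t_i)\;.
  \]

  Suppose that $N=\lceil L/k\rceil$ points can be chosen. By
  \eqref{eq:MN}, for each $i\le N$ there is a family $\mathcal F_i$ of at
  least $\exp(L^{q+1}/k)$ holomorphic functions, bounded by $1$ on $D'$,
  which is $e^{-L}$-distinguishable on $X_{t_i}$. The functions
  \[
  \frac1N\sum_{i=1}^Np_{i-1}(z_1)f_i(z')\;,\qquad f_i\in\mathcal F_i\;,
  \]
  are bounded by $1$ on $D$. Take two different choices $(f_i)$ and
  $(g_i)$, and let $i$ be the first index with $f_i\ne g_i$. On the
  hyperplane $z_1=t_i$ the two functions differ by
  $N^{-1}p_{i-1}(t_i)(f_i-g_i)$. So their distance in $C(X)$ exceeds
  $e^{-2L}/N\ge2e^{-3L}$. By \eqref{eq:MN} we get
  $h_X^D(3L)\ge NL^{q+1}/k$, contrary to \eqref{eq:Lk}.

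  Thus the process stops after $i<L/k$ steps, and $|p_i|<e^{-L}$ on
  $T_k$. If $i=0$, then $T_k$ is empty. Otherwise we use Cartan's lemma
  \cite[Chapter I]{Levin}: the set where a monic polynomial of degree
  $i$ has modulus less than $\eta^i$ is covered by disks whose radii add
  up to at most $2e\eta$. Since $e^{-L/i}\le e^{-k}$, the set $T_k$ is
  covered by disks whose radii add up to at most $2e^{1-k}$. Hence the
  set $T$ of points lying in infinitely many $T_k$ has zero length. If
  $t\notin T$, then $h^{D'}_{X_t}(L_k)<k^{-1}L_k^{q+1}$ for all large
  $k$, and $X_t$ is $(q-1)$-small.
\end{proof}

\begin{corollary}
  \label{cor:dim}
  If $W\subset\bbC^n$ is locally closed and $q$-small, then
  $H^j_c(W)=0$ for $j>2q$. If $q=0$, then $W$ is totally disconnected.
\end{corollary}
\begin{proof}
  The first statement is trivial for $n=0$ and for $q=-1$. In general it
  follows by induction on $n$ from Lemma \ref{lem:slice} and Lemma
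  \ref{lem:leray} with $m=2q-2$. If $q=0$, then by Lemma
  \ref{lem:slice} the projection of $W$ to each coordinate axis has zero
  length.
\end{proof}

\section{Polynomially Convex Pairs}
\label{sec:pairs}

Theorems \ref{thm:stein} and \ref{thm:main} are special cases of the
following statement.

\begin{theorem}
  \label{thm:vanishing}
  Let $Y\subset X$ be polynomially convex compact subsets of $\bbC^n$.
  If $X\setminus Y$ is $q$-small, then $H^j_c(X\setminus Y)=0$ for
  $j>q$.
\end{theorem}

We will separate points from $Y$ by half-spaces in suitable global
coordinates. This is made possible by a result of
Anders\'en--Lempert theory.

\begin{lemma}
  \label{lem:auto}
  Let $n\ge2$, let $Y\subset\bbC^n$ be compact and polynomially convex,
  and let $x\notin Y$. There is a holomorphic automorphism of $\bbC^n$
  whose first component $\varphi$ satisfies $\re\varphi\le0$ on $Y$ and
  $\re\varphi(x)>0$.
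\end{lemma}
\begin{proof}
  By \cite[Proposition 2.1]{F99}, for every $x'\notin Y$ there is an
  automorphism $\Phi$ with $\Phi(x)=x'$ and $|\Phi(z)-z|<1$ on $Y$. Take
  $\re x'_1$ large, and compose $\Phi$ with a translation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
  Denote the statement of the theorem by $S(n,q)$. For $q\le0$ it
  follows from Corollary \ref{cor:dim}. For $q\ge n$ it follows from
  Lemma \ref{lem:browder} and the exact sequence
  \[
  \cH^{j-1}(Y)\to H^j_c(X\setminus Y)\to\cH^j(X)\;.
  \]
  These two cases settle $n=1$. We now use ascending induction on $n$
  and, for fixed $n$, descending induction on $q$. So let $1\le q<n$,
  and assume $S(n,q+1)$, $S(n-1,q)$ and $S(n-1,q-1)$.

  We first treat a half-space. We claim that \emph{if $X$ is
  polynomially convex and $W=X\cap\{\re z_1>0\}$ is $q$-small, then
  $H^j_c(W)=0$ for $j>q$.}

  By (C2) it is enough to prove this for the sets
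  $X\cap\{\re z_1>\delta\}$, $\delta>0$. The compact set
  $X\cap\{\re z_1\ge\delta\}$ is polynomially convex and $q$-small.
  After a translation we may therefore assume that $X$ itself is
  $q$-small.

  Let $Z\subset\bbC^{n-1}$ be the polynomially convex hull of the
  projection of $X$ under $z\mapsto z'$. It is $q$-small by Lemmas
  \ref{lem:invariance} and \ref{lem:hull}. Let $Q\subset\bbC$ be a closed
  disk centered at $0$ such that $X\subset Q\times Z$. Put
  \[
  C=Q\times Z\;,\qquad C_-=C\cap\{\re z_1\le0\}\;,\qquad
  X'=\widehat{C_-\cup X}\;.
  \]
  These sets are polynomially convex, and $C_-\subset X'\subset C$. The
  set $C$ is $(q+1)$-small by Lemma \ref{lem:cylinder}. The set
  \[
  W'=X'\setminus C_-=X'\cap\{\re z_1>0\}
  \]
  is $q$-small by Lemma \ref{lem:hull}, and $W$ is closed in $W'$.

  Let $j>q$. Since $W'$ is closed in $C\setminus C_-$, we have the exact
  sequence
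  \[
  H^j_c(C\setminus C_-)\to H^j_c(W')\to H^{j+1}_c(C\setminus X')\;.
  \]
  The first group vanishes because $C_-$ is a deformation retract of
  $C$. The last one vanishes by $S(n,q+1)$. Hence
  \begin{equation}
    \label{eq:Wprime}
    H^j_c(W')=0\;.
  \end{equation}

  The slices of $W'\setminus W$ are empty for $\re t\le0$. For $\re t>0$
  they are equal to $X'_t\setminus X_t$, where $X_t\subset X'_t$ are
  polynomially convex in $\bbC^{n-1}$. By Lemma \ref{lem:slice} all these
  slices are $q$-small, and they are $(q-1)$-small for $t$ outside a set
  $T$ of zero length. By $S(n-1,q)$ their cohomology with compact
  supports vanishes in degrees above $q$. By $S(n-1,q-1)$ it vanishes in
  degrees above $q-1$ when $t\notin T$. Lemma \ref{lem:leray} with
  $m=q-1$ gives
  \begin{equation}
    \label{eq:difference}
    H^{j+1}_c(W'\setminus W)=0\;.
  \end{equation}
  The claim follows from \eqref{eq:Wprime}, \eqref{eq:difference} and the
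  exact sequence
  \[
  H^j_c(W')\to H^j_c(W)\to H^{j+1}_c(W'\setminus W)\;.
  \]

  Now let $(X,Y)$ be as in the theorem. By Lemma \ref{lem:auto} there
  are first components $\varphi_1,\varphi_2,\dots$ of automorphisms such
  that $\re\varphi_i\le0$ on $Y$ and the open sets $\{\re\varphi_i>0\}$
  cover $X\setminus Y$. Put
  \[
  X^{(0)}=X\;,\qquad X^{(i)}=X^{(i-1)}\cap\{\re\varphi_i\le0\}\;.
  \]
  These polynomially convex sets decrease to $Y$. Automorphisms preserve
  both polynomial convexity and $q$-smallness, so the claim gives
  $H^j_c(X^{(i-1)}\setminus X^{(i)})=0$ for $j>q$. By (C1) and induction
  on $i$ we obtain $H^j_c(X\setminus X^{(i)})=0$. Finally,
  $H^j_c(X\setminus Y)=0$ by (C2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  Apply Theorem \ref{thm:vanishing} with $q$ equal to the integer part
  of $\kdim X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stein}]
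  Embed $S$ as a closed submanifold of some $\bbC^k$. The
  $\mathcal O(S)$-convex hull of a compact subset of $S$ then coincides
  with its polynomially convex hull. A compact pluripolar set
  $E\subset S$ is a finite union of holomorphic images of compact
  pluripolar subsets of $\bbC^n$. By Lemmas \ref{lem:invariance} and
  \ref{lem:pluripolar} we have $h_E^D(L)=o(L^{n+1})$, so $E$ is
  $(n-1)$-small. The first statement now follows from Theorem
  \ref{thm:vanishing}.

  Let $E$ be the support of an $n$-cycle $\sigma$, and suppose that $E$
  is pluripolar. Then $\widehat E$ is $(n-1)$-small by Lemma
  \ref{lem:hull}, and so $\cH^n(\widehat E)=0$. Thus every class in
  $H^n(S;G)$ vanishes on some neighborhood of $\widehat E$, and hence on
  $\sigma$. For $G=\bbQ/\bbZ$ these classes separate the elements of
  $H_n(S;\bbZ)$.
\end{proof}

In the rest of the paper $G=\bbZ$. By Alexandroff's theorem
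\cite[Chapter VIII]{HW}, a compact set $X\subset\bbC^n$ has covering
dimension $\dim X\le m$ if $\cH^{m+1}(X,Y)=0$ for all closed
$Y\subset X$. So Corollary \ref{cor:dim} and Theorem \ref{thm:vanishing}
give the following result. Its second part extends Pinchuk's theorem to
sets which need not be manifolds.

\begin{corollary}
  \label{cor:totallyreal}
  For every nonempty compact $X\subset\bbC^n$ we have
  $\dim X\le2\,\kdim X$. Suppose that all compact subsets of $X$ are
  polynomially convex, as happens when polynomials are dense in $C(X)$.
  Then $\dim X\le\kdim X$, and if $\dim X\ge n$, then $X$ is not
  pluripolar.
\end{corollary}

In the top degree no convexity of the small set is needed.

\begin{corollary}
  \label{cor:top}
  Let $q\ge1$, let $E\subset\bbC^n$ be a $q$-small compact set, and let
  $Y$ be a polynomially convex compact set. Then
  $H^{2q}_c(E\setminus Y)=0$.
\end{corollary}
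\begin{proof}
  The set $W=\widehat{Y\cup E}\setminus Y$ is $q$-small by Lemma
  \ref{lem:hull}, and $E\setminus Y$ is closed in $W$. In the exact
  sequence
  \[
  H^{2q}_c(W)\to H^{2q}_c(E\setminus Y)\to H^{2q+1}_c(W\setminus E)
  \]
  the first group vanishes by Theorem \ref{thm:vanishing}, and the last
  one by Corollary \ref{cor:dim}.
\end{proof}

\section{Topological Manifolds}
\label{sec:manifolds}

We begin with manifolds of the middle dimension.

\begin{proof}[Proof of Theorem \ref{thm:ball}]
  Let $|x|=1$, and write $f(x)=a+ib$ with $a,b\in\bbR^n$. Then
  \[
  |a-x|+|b|\le\sqrt2\,|f(x)-x|<1\;,
  \]
  so $|a|>|b|$. Since $\re\sum z_k^2=|a|^2-|b|^2$ at $z=a+ib$, there are
  $\delta,R>0$ such that $f(\partial B)$ lies in the polynomially convex
  set
  \[
  Y=\left\{z: |z|\le R,\ \re\sum z_k^2\ge\delta\right\}\;.
  \]
  Define $\rho:Y\to\partial B$ by $\rho(z)=\re z/|\re z|$. The map
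  $\rho\circ f:\partial B\to\partial B$ is homotopic to the identity,
  because $|a-x|<1$.

  Suppose that $f(B)$ is pluripolar, and let $X=\widehat{Y\cup f(B)}$. By
  Lemmas \ref{lem:pluripolar} and \ref{lem:hull} the set $X\setminus Y$
  is $(n-1)$-small. So $\cH^n(X,Y)=0$, and the restriction
  $\cH^{n-1}(X)\to\cH^{n-1}(Y)$ is surjective. For every
  $\omega\in\cH^{n-1}(\partial B)$ the class $\rho^*\omega$ therefore
  extends to $X$. Pulling the extension back by $f$, we extend $\omega$
  to $B$. This is impossible, since
  $\cH^{n-1}(B)\to\cH^{n-1}(\partial B)$ is not surjective.
\end{proof}

\begin{remark}
  For $n\ge2$ the map
  \[
  f(x)=\left(\frac{x_1-ix_2}{2},\frac{x_2+ix_1}{2},x_3,\dots,x_n\right)
  \]
  satisfies $|f(x)-x|\le1/\sqrt2$ on $B$, and its image lies in the
  hyperplane $z_2=iz_1$. So the constant is sharp.
\end{remark}

\begin{corollary}
  \label{cor:stable}
  Let $U\subset\bbR^m$ be open, and let $f:U\to\bbC^n$ be continuous.
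  Suppose that $f$ is differentiable at one point $a$, and that the image
  of $df_a$ spans $\bbC^n$ over $\bbC$. Then there is $\ve>0$ such that
  $g(U)$ is not pluripolar for any continuous $g:U\to\bbC^n$ with
  $|g-f|<\ve$.
\end{corollary}
\begin{proof}
  After a complex affine change of coordinates, $f(a)=0$ and there are
  vectors $v_1,\dots,v_n$ which $df_a$ maps to the standard basis. Fix
  $\delta>0$ small enough, and then take $\ve$ small compared with
  $\delta$. The map $x\mapsto\delta^{-1}g(a+\delta\sum x_kv_k)$ satisfies
  the hypothesis of Theorem \ref{thm:ball}.
\end{proof}

Next we consider codimension two. The following lemma says that a small
set which avoids a Hartogs figure has no cohomology in the top degree.

\begin{lemma}
  \label{lem:hartogs}
  Let $n\ge2$ and $0<r<1$. Let $F$ be an $(n-1)$-small, relatively closed
  subset of $\Delta(0,1)\subset\bbC^n$. If $|z_{n-1}|\ge r$ and
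  $|z_n|\le r$ on $F$, then $H^{2n-2}_c(F)=0$.
\end{lemma}
\begin{proof}
  Let $n=2$ and $r<s<1$. The image $E$ of $F\cap\{|z_1|\le s\}$ under
  the map $(1/z_1,z_2)$ is compact and $1$-small. Let
  $Y=\{|z_1|\le1/s,\ |z_2|\le1\}$. Then $E\setminus Y$ is homeomorphic to
  $F\cap\{|z_1|<s\}$, so $H^2_c(F\cap\{|z_1|<s\})=0$ by Corollary
  \ref{cor:top}. Let $s\to1$ and use (C2).

  For $n\ge3$ we argue by induction. Every slice $F_t$ is a proper closed
  subset of the unit polydisk in $\bbC^{n-1}$, so $H^b_c(F_t)=0$ for
  $b\ge2n-2$ by (C4). For $t$ outside a set of zero length, $F_t$ is
  $(n-2)$-small. For such $t$ we have $H^b_c(F_t)=0$ for $b\ge2n-4$, by
  the induction hypothesis and Corollary \ref{cor:dim}. Apply Lemma
  \ref{lem:leray} with $m=2n-5$.
\end{proof}

\begin{proof}[Proof of the second part of Theorem \ref{thm:codim2}]
  Each point of $M$ is the center of an open ball $\Omega$ in which
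  $M\cap\Omega$ is closed. We check that $\Omega\setminus M$ is
  pseudoconvex by the criterion of Hartogs figures
  \cite[Chapter II]{FG}. Let $\Psi:\Delta(0,1)\to\bbC^n$ be an injective
  holomorphic map which sends a figure
  \[
  \left\{z\in\Delta(0,1):\ \max_{k<n}|z_k|<r\ \text{ or }\ |z_n|>r\right\}
  \]
  into $\Omega\setminus M$. We have to show that the whole polydisk is
  sent into $\Omega\setminus M$. Its image lies in $\Omega$ by the
  maximum principle. So $F=\Psi^{-1}(M)$ is closed in $\Delta(0,1)$, and
  it is a pluripolar manifold of dimension $2n-2$ or empty. Put
  \[
  F^{(i)}=F\cap\{|z_k|<r\ \text{ for }\ i<k<n\}\;,\qquad
  i=0,\dots,n-1\;.
  \]
  Then $F^{(0)}$ is empty. If $F^{(i-1)}$ is empty, then $|z_i|\ge r$ on
  $F^{(i)}$. After rescaling and permuting the coordinates, Lemma
  \ref{lem:hartogs} gives $H^{2n-2}_c(F^{(i)})=0$. By (C3), $F^{(i)}$ is
  empty. Hence $F=F^{(n-1)}$ is empty.
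\end{proof}

Complex curves in $\bbC^2$ are pluripolar. So, in view of Lemma
\ref{lem:pluripolar}, Theorem \ref{thm:surface} and the first part of
Theorem \ref{thm:codim2} both follow from our last result.

\begin{theorem}
  \label{thm:smallsurface}
  A $1$-small topological surface $M\subset\bbC^n$ is a complex curve.
\end{theorem}

The case $n=1$ is trivial, so let $n\ge2$. We need two lemmas. Closures
and boundaries of subsets of $M$ are taken in $M$.

\begin{lemma}
  \label{lem:maximum}
  Let $V$ be a nonempty, relatively compact open subset of $M$. If
  $\psi$ is smooth and plurisubharmonic on a neighborhood of
  $\overline V$ in $\bbC^n$, then
  $\max_{\overline V}\psi=\max_{\partial V}\psi$.
\end{lemma}
\begin{proof}
  Apply Corollary \ref{cor:top} with $q=1$, $E=\overline V$ and
  $Y=\widehat{\partial V}$. The set $E\setminus Y$ is open in $M$, so it
  is empty by (C3). Thus
  \begin{equation}
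    \label{eq:inhull}
    \overline V\subset\widehat{\partial V}
  \end{equation}
  for every such $V$. If the conclusion fails, then for small $\eta>0$
  the maximum of $\psi+\eta|z|^2$ over $\overline V$ is attained at a
  point $x\in V$. The Levi polynomial of this function at $x$ is a
  holomorphic polynomial $p$ with $p(x)=0$ and $\re p<0$ on
  $M\setminus\{x\}$ near $x$. This contradicts \eqref{eq:inhull} for a
  small neighborhood of $x$.
\end{proof}

\begin{lemma}
  \label{lem:hyperplane}
  Let $X\subset\bbC^n$ be compact and $1$-small. There is a linear
  function $\ell\ne0$ such that $X\cap\{\ell=0\}$ is totally
  disconnected.
\end{lemma}
\begin{proof}
  For $a\in\bbC^n$ put $\ell_a=\sum a_iz_i$. For $1\le i\le n$ and
  $k\ge1$, let $B_{ik}$ be the set of all $a$ such that $\ell_a$ vanishes
  on a continuum of diameter at least $1/k$ in $X\cap\{|z_i|\ge1/k\}$.
  This set is closed, by compactness in the Hausdorff metric.

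  We show that $B_{ik}$ has no interior, taking $i=1$. On $\{z_1\ne0\}$
  use the coordinates $\zeta=(1/z_1,z_2/z_1,\dots,z_n/z_1)$. The equation
  $\ell_a=0$ becomes $\sum_{i\ge2}a_i\zeta_i=-a_1$. Fix
  $(a_2,\dots,a_n)\ne0$. By Lemmas \ref{lem:invariance} and
  \ref{lem:slice}, for $a_1$ outside a set of zero length this hyperplane
  meets $X\cap\{|z_1|\ge1/k\}$ in a $0$-small set. Such a set is totally
  disconnected by Corollary \ref{cor:dim}, so $a\notin B_{1k}$.

  By Baire's theorem some $a\ne0$ lies in none of the sets $B_{ik}$.
  Every nondegenerate continuum contains a nondegenerate subcontinuum on
  which some coordinate has no zeros. So $X\cap\{\ell_a=0\}$ contains no
  nondegenerate continuum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smallsurface}]
  Fix a point of $M$, which we take to be the origin. Let $M_0\subset M$
  be a neighborhood of it which is homeomorphic to $\bbR^2$. Apply Lemma
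  \ref{lem:hyperplane} to a compact neighborhood of $0$ in $M_0$. We get
  a linear function $\ell$ and an open neighborhood $V\Subset M_0$ of $0$
  such that $\ell\ne0$ on $\partial V$. Let $\Delta\subset\bbC$ be an open
  disk centered at $0$ and disjoint from $\ell(\partial V)$. Put
  $U=V\cap\ell^{-1}(\Delta)$. Then $\ell:U\to\Delta$ is proper.

  We first construct a Riemann surface. The connected components of the
  fibers of $\ell|_U$ form an upper semicontinuous decomposition of $U$
  into continua. Let $\pi:U\to U'$ be the quotient map. It is proper, and
  $\ell=\ell'\circ\pi$, where $\ell':U'\to\Delta$ is continuous and has
  compact totally disconnected fibers. This is the monotone-light
  factorization \cite{Whyburn}.

  No element $\Gamma$ of the decomposition separates the plane $M_0$.
  Indeed, let $O$ be a bounded component of $M_0\setminus\Gamma$. By Lemma
  \ref{lem:maximum}, $\ell$ is constant on the connected set
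  $\Gamma\cup O$. This set avoids $\partial V$, so it lies in $U$, and
  $\Gamma$ is not a component of a fiber. This is a contradiction. Thus
  the elements of the decomposition are cell-like, and $U'$ is a surface
  by Moore's theorem \cite[Section 25]{Daverman}.

  The map $\ell'$ is open. To see this, let $\zeta\in U'$. The fiber
  through $\zeta$ is totally disconnected, so $\zeta$ has arbitrarily
  small relatively compact open neighborhoods $O$ for which the distance
  $\delta$ from $\ell'(\zeta)$ to $\ell'(\partial O)$ is positive. If
  $|a-\ell'(\zeta)|<\delta/2$, then $a\in\ell'(\overline O)$. Otherwise
  the function $|\ell-a|^{-2}$ would violate Lemma \ref{lem:maximum} on
  $\pi^{-1}(O)$.

  By Sto\"{\i}low's theorem \cite{Stoilow}, a continuous open map with
  totally disconnected fibers from a surface to $\bbC$ is holomorphic for
  some complex structure on the surface. We give $U'$ this structure.

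  It remains to show that $\pi$ is injective and that $\pi^{-1}$ is
  holomorphic. For a polynomial $g$ define
  \[
  s_g(\zeta)=\max_{\pi^{-1}(\zeta)}\re g\;,\qquad\zeta\in U'\;.
  \]
  This function is upper semicontinuous. Away from the critical points of
  $\ell'$, use $\ell'$ as a local coordinate. Apply Lemma
  \ref{lem:maximum} to $\re(g-P(\ell))$ on the preimages of small disks,
  where $P$ is any polynomial in one variable. It follows that $s_g$ is
  subharmonic there. At a critical point $\zeta_0$ the same lemma with
  $P=0$ gives $s_g(\zeta_0)=\limsup_{\zeta\to\zeta_0}s_g(\zeta)$, the
  limit being taken over $\zeta\ne\zeta_0$. Hence $s_g$ is subharmonic on
  all of $U'$.

  By Lemma \ref{lem:slice} and Corollary \ref{cor:dim}, the set
  $M\cap\{\ell=t\}$ is totally disconnected for almost every $t$. So the
  continuum $\pi^{-1}(\zeta)$ is a point for almost every $\zeta$. The
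  subharmonic function $s_g+s_{-g}$ therefore vanishes almost everywhere,
  and hence everywhere. This means that every polynomial is constant on
  the fibers of $\pi$, so $\pi$ is a homeomorphism. Moreover,
  $s_g=-s_{-g}$ is harmonic. Thus $g\circ\pi^{-1}$ is harmonic for every
  polynomial $g$.

  We conclude by an argument of Rudin \cite{Rudin}. Let
  $w=z_k\circ\pi^{-1}$. Both $w$ and $\ell'w$ are harmonic, so
  \[
  0=\partial\bar\partial(\ell'w)=d\ell'\wedge\bar\partial w\;.
  \]
  Hence $w$ is holomorphic. So $U$ is the image of a Riemann surface
  under a holomorphic map which is a homeomorphism onto $U$. Since $U$ is
  locally closed, it is a complex curve by the proper mapping theorem.
\end{proof}

\end{document}
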